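# Blocks of modular categories, spherical structures in odd dimension, and classification by global dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every fusion category of odd dimension has a spherical structure. This is the odd case of the pivotal conjecture of Etingof, Nikshych and Ostrik. We classify all fusion categories of prime global dimension, assuming no braiding or pivotal structure, and all modular categories of square-free global dimension. We also show that fusion categories of Frobenius–Perron dimension $pq^ar^b$ are weakly group-theoretical. The main tool is a new structure theorem: the $p$-blocks of the fusion ring of a modular category are exactly the minimal coordinate subspaces preserved by the $p$-part of the modular group.

## 1. Results

All categories are over $\mathbb C$. We call an algebraic integer *odd* if its norm is odd.

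Etingof, Nikshych and Ostrik conjectured that every fusion category is pivotal [ENO1, Conjecture 2.8]. They proved this for pseudo-unitary categories [ENO1, Proposition 8.23], and it follows for their Galois conjugates. To my knowledge this is the best previous general criterion.

**Theorem 1.** *If $\operatorname{FPdim}\mathcal C$ is odd, then the fusion category $\mathcal C$ admits a spherical structure. In particular, this holds if the global dimension $\dim\mathcal C$ is odd.*

The hypothesis depends only on the fusion rules, and the dimension need not be rational.

Let $\mathrm{Fib}$ and $\mathrm{YL}$ be the rank-two categories of dimensions $(5\pm\sqrt5)/2$.

**Theorem 2.** *A fusion category of prime global dimension $p$ is pointed, or else $p=5$ and it is equivalent to $\mathrm{Fib}\boxtimes\mathrm{YL}$.*

Ostrik proved this for $p\le3$, and for spherical categories with $p=5$ [O2, Example 5.1.2]. Yu settled the pre-modular case for $p=7$ and asked about all $p$ [Y1]. Schopieray answered that question, and also treated spherical categories when $(p-1)/2$ is prime [S]. Meng and Yu recently treated spherical categories for certain primes $p=4q+1$ with $q$ prime [MY].

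**Theorem 3.** *A modular category whose global dimension is a square-free integer is a Deligne product of modular categories of prime dimension. Hence it is pointed, or is tensor equivalent to the product of a pointed category with $\mathrm{Fib}\boxtimes\mathrm{YL}$.*

*A pre-modular category of square-free dimension whose transparent simple objects have positive dimension is an equivariantization of such a category, or of its product with $\mathrm{sVec}$.*

The square-free dimensions previously classified were those up to $10$ [Y1], primes [S], and twice primes [Y2].

**Theorem 4.** *Let $p,q,r$ be distinct primes. Every fusion category of Frobenius–Perron dimension $pq^ar^b$ is weakly group-theoretical.*

This was known in dimensions $q^ar^b$ and $60$, for integral categories of dimension $pqr$ [ENO2], and in dimensions $84$ and $90$ [DNV]. By [ENO2, Theorem 1.5], Theorem 4 proves Kaplansky's sixth conjecture for semisimple Hopf algebras of dimension $pq^ar^b$.

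All four theorems use the block theorem, Theorem 3.2. It also yields a Frobenius theorem for indicators (Corollary 3.3), and the bound $\operatorname{ord}T\mid4\dim\mathcal M$ for modular categories of integer dimension (Corollary 3.5). We do not settle the pivotal conjecture in even dimension, or the question in [Y1] on modular categories of dimension $p^2$.

## 2. Background

Let $\mathcal M$ be a modular category with simple objects $X_i$ $(i\in I)$, where $X_0=\mathbf 1$. Write $d_i$ for their dimensions and $\theta_i$ for their twists. Put $T=\operatorname{diag}(\theta_i)$ and $N=\operatorname{ord}T$. The matrix $s=S/\sqrt{\dim\mathcal M}$, in the conventions of [NS], is symmetric and unitary.

Let $V$ be the complexified Grothendieck ring, with orthonormal basis $e_i=[X_i]$. Its characters are $\chi_l(X_i)=s_{il}/s_{0l}$, and these values are algebraic integers. Put
$$f_l=s_{0l}^{-2}=\dim\mathcal M/d_l^2=\sum_i|\chi_l(X_i)|^2 .$$
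By the Verlinde formula, multiplication by $x\in V$ has matrix
$$L_x=s^{-1}D_xs,\qquad D_x=\operatorname{diag}(\chi_l(x)).$$

We use the following published results.

**(F1) Congruence property** [DLN, Theorem II]. For a suitable root of unity $\beta$, the matrices $s$ and $t=\beta T$ are the images of the standard generators under a representation $\rho$ of $\mathrm{SL}_2(\mathbb Z)$. It factors through $\mathrm{SL}_2(\mathbb Z/m)$, where $m=\operatorname{ord}t$, and has entries in $\mathbb Q(\zeta_m)$.

For $a\in(\mathbb Z/m)^\times$, let $\sigma_a(\zeta_m)=\zeta_m^a$. Then $G_a=\rho(\operatorname{diag}(a,a^{-1}))$ is a signed permutation matrix, and
$$\sigma_a(s)=G_as=sG_a^{-1}.$$
Note that $N\mid m$. The relation $(st)^3=s^2$ gives
$$sts=t^{-1}st^{-1},\qquad u:=sts^{-1}=s^{-1}ts=t^{-1}s^{-1}t^{-1}.\tag{1}$$

**(F2) Cauchy theorem** [BNRW, Theorem 3.9]. The primes dividing $N$ are those dividing the norm of $\dim\mathcal M$. Also $d_i\in\mathbb Q(\zeta_N)$ [NS, §5].

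**(F3) Centers** [EGNO, §8.20 and §9.2], [O1, Theorem 2.5]. If $\mathcal C$ is spherical, then $\mathcal Z(\mathcal C)$ is modular of dimension $(\dim\mathcal C)^2$, and one may take $\beta=1$. Let $F$ be the forgetful functor, and put $n_Z=[F(Z):\mathbf 1]$ for simple $Z$. Then
$$\sum_Z[F(Z):X]\,d_Z=d_X\dim\mathcal C,\qquad \sum_Zn_Z^2=\operatorname{rank}\mathcal C,\qquad n_Z\neq0\Rightarrow\theta_Z=1 .$$

**(F4) Rotation operators** [NS, §§2 and 5]. Let $\mathcal C$ be spherical, $X\in\mathcal C$ any object, $W\in\mathcal Z(\mathcal C)$ simple, and $n\ge1$. There is an operator $E$ on $\operatorname{Hom}(F(W),X^{\otimes n})$ with $E^n=\theta_W^{-1}$ and
$$\operatorname{Tr}E=\frac1{\dim\mathcal C}\sum_Z S_{WZ}\,\theta_Z^n\,\dim\operatorname{Hom}(F(Z),X).$$
The traces of all powers of $E$ lie in the field generated by the twists of $\mathcal Z(\mathcal C)$.

**Lemma 2.1.** *Let $X\in\mathcal M$, $a,b\in I$ and $n\ge1$. There is an operator $E$, on a space of dimension $(L_X^n)_{ab}$, with characteristic polynomial in $\mathbb Q(\zeta_N)[x]$, such that*
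$$E^n=\theta_b/\theta_a,\qquad \operatorname{Tr}E=(u^nD_Xu^{-n})_{ab}.$$

*Proof.* We have $\mathcal Z(\mathcal M)=\mathcal M\boxtimes\mathcal M^{\rm rev}$. Its simple object $X_i\boxtimes X_j^*$ has twist $\theta_i/\theta_j$, and $\dim\operatorname{Hom}(X_i\otimes X_j^*,Y)=(L_Y)_{ij}$. Apply (F4) to $W=X_a\boxtimes X_b^*$. The trace is
$$\sum_{i,j}s_{ai}\overline{s_{bj}}\,(\theta_i/\theta_j)^n(L_X)_{ij}=(st^nL_Xt^{-n}s^{-1})_{ab}=(u^nD_Xu^{-n})_{ab}.\qquad\square$$

## 3. The block theorem

Fix a prime $p$ and an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. Let $O\subset\overline{\mathbb Q}$ be the resulting valuation ring and $\mathfrak p$ its maximal ideal. Put $\Lambda=\bigoplus_i Oe_i$, a subring of $V$.

Two indices $i,j$ lie in the same **$p$-block** if $\chi_i\equiv\chi_j\pmod{\mathfrak p}$ on $\Lambda$. Let $B_0$ be the block containing $0$.

For $J\subset I$, let $V_J$ be the span of the $e_j$ with $j\in J$, and let $P_J$ be the orthogonal projection onto it. Let $\varepsilon_J\in V$ be the idempotent with $D_{\varepsilon_J}=P_J$. The coefficient of $e_a$ in $\varepsilon_J$ is
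$$\sum_{l\in J}\overline{s_{al}}\,s_{l0}=\sum_{l\in J}\overline{\chi_l(X_a)}/f_l.\tag{2}$$

**Lemma 3.1.** *We have $\varepsilon_J\in\Lambda$ if and only if $J$ is a union of blocks.*

*Proof.* If $\varepsilon_J\in\Lambda$, its character values $0,1$ are constant on blocks.

Conversely, let $B$ be a block. For each $j\notin B$, choose an object $Y_j$ with $\chi_j(Y_j)\not\equiv\chi_l(Y_j)$ for $l\in B$. Put $y=\prod_{j\notin B}(Y_j-\chi_j(Y_j))\in\Lambda$. Then $\chi_l(y)$ is a unit for $l\in B$ and is zero otherwise. Hence $\varepsilon_B=1-\prod_{l\in B}(1-y/\chi_l(y))\in\Lambda$. $\square$

Write $m=m_pm_{p'}$, where $m_p$ is the $p$-part of $m$. Correspondingly $\mathrm{SL}_2(\mathbb Z/m)=\Gamma_p\times\Gamma_{p'}$, and we get commuting factorizations
$$s=s_ps_{p'},\qquad t=t_pt_{p'},\qquad u=u_pu_{p'}.$$
The group $\rho(\Gamma_p)$ is generated by $t_p$ and $u_p=st_ps^{-1}=s^{-1}t_ps$, and likewise for $p'$. We have $t_p=\operatorname{diag}(\tau_i)$, where $\tau_i$ is the $p$-part of the root of unity $\beta\theta_i$.

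Call $X_i$ **$p$-regular** if $\theta_i$ has order prime to $p$. Equivalently, $\tau_i=\tau_0$.

**Theorem 3.2.**

1. *$V_J$ is $\Gamma_p$-stable if and only if $J$ is a union of $p$-blocks.*
2. *Every idempotent of $\Lambda$ is a linear combination of $p$-regular simple objects.*
3. *If $i,j$ lie in the same $p$-block, then $\theta_i/\theta_j$ has $p$-power order.*
4. *All matrices in $\rho(\Gamma_{p'})$ have entries in $O$.*

Parts 1 and 2 are analogues of theorems of Brauer and Osima on finite groups. The idea of reducing rotation operators modulo $p$ comes from the proofs of Cauchy's theorem in [KSZ] and [BNRW].

*Proof.* **Step 1: blocks are stable.** Suppose $\tau_a\ne\tau_b$, and apply Lemma 2.1 with $n=p^e$. Every eigenvalue of $E$ is a root of unity of order divisible by $p^{e+1}$. Its degree over $\mathbb Q(\zeta_N)$ therefore has $p$-adic valuation at least $e-v_p(\varphi(N))$. Factoring the characteristic polynomial over $\mathbb Q(\zeta_N)$ gives the same bound for its degree. Thus
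$$(L_X^{p^e})_{ab}=\sum_l\overline{s_{al}}\,s_{lb}\,\chi_l(X)^{p^e}\longrightarrow0\quad p\text{-adically as }e\to\infty .$$

Take $e=h!$ and let $h\to\infty$. Then $\chi_l(X)^{p^e}$ tends to the Teichmüller lift of the residue of $\chi_l(X)$. This limit depends only on the block $B$ of $l$; call it $\omega_B(X)$. We obtain
$$\sum_B\omega_B(X)\,(L_{\varepsilon_B})_{ab}=0\quad\text{for every object }X.$$

The $\omega_B$ are distinct unital multiplicative functions on the monoid of isomorphism classes of objects. By Dedekind's lemma they are linearly independent. Hence $(L_{\varepsilon_B})_{ab}=0$ whenever $\tau_a\ne\tau_b$.

Taking $b=0$ and using Lemma 3.1 proves part 2. Moreover, $L_{\varepsilon_B}$ commutes with $t_p$, so $P_B=sL_{\varepsilon_B}s^{-1}$ commutes with $u_p$. It also commutes with $t_p$, so $V_B$ is $\Gamma_p$-stable.

**Step 2: a Frobenius congruence.** Let $Q>1$ be a power of $p$ with $m_p\mid Q$ and $Q\equiv1\pmod{m_{p'}}$. Put $g=tu_p^{-1}t^{-1}\in\rho(\Gamma_p)$. We claim that, for every object $X$, the matrix $gL_Xg^{-1}$ has entries in $O$ and
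$$gL_Xg^{-1}\equiv L_X^Q\pmod{\mathfrak p}.\tag{3}$$

Apply Lemma 2.1 with $n=Q$. We have $u^Q=u_p^{-1}u$, and (1) gives $uD_Xu^{-1}=t^{-1}L_Xt$. Therefore
$$\operatorname{Tr}E=(t^{-1}gL_Xg^{-1}t)_{ab}=\xi\,(gL_Xg^{-1})_{ab},\qquad \xi=\theta_b/\theta_a .$$
Each eigenvalue $\lambda$ of $E$ satisfies $\lambda^Q=\xi\equiv\xi^Q$, and so $\lambda\equiv\xi$. Hence $\operatorname{Tr}E\equiv\xi\,(L_X^Q)_{ab}$, which proves the claim.

**Step 3: stable sets are unions of blocks.** Suppose $V_J$ is stable. By unitarity, $P_J$ commutes with $\rho(\Gamma_p)$. Since $s$ normalizes this group, $L_{\varepsilon_J}=s^{-1}P_Js$ commutes with it too.

Suppose $\varepsilon_J\notin\Lambda$. Choose $\lambda\in\mathfrak p$ such that $x=\lambda\varepsilon_J=\sum x_ie_i$ lies in $\Lambda\setminus\mathfrak p\Lambda$. Choose $Q$ as in Step 2 so that also $x_i^Q\equiv x_i$ for all $i$. The matrices $L_{X_i}$ commute, so (3) gives
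$$L_x^Q\equiv\sum_ix_iL_{X_i}^Q\equiv gL_xg^{-1}=L_x\pmod{\mathfrak p}.$$
Applying this to $e_0$ gives $x\equiv x^Q=\lambda^{Q-1}x\equiv0$, a contradiction. With Lemma 3.1, this proves part 1.

**Step 4.** The eigenspaces of $t_{p'}$ are $\Gamma_p$-stable coordinate subspaces. By part 1, $t_{p'}$ is therefore scalar on each $V_B$, which is part 3.

It follows that $u_{p'}=s^{-1}t_{p'}s$ is a linear combination of the $L_{\varepsilon_B}$ whose coefficients are roots of unity. So $t_{p'}$ and $u_{p'}$ have entries in $O$. They generate the finite group $\rho(\Gamma_{p'})$, which proves part 4. $\square$

For a spherical fusion category $\mathcal C$, put $\nu_n(\mathcal C)=\sum_X\nu_n(X)d_X$. Here $X$ runs over the simple objects and $\nu_n$ is the $n$-th Frobenius–Schur indicator. For $\operatorname{Rep}G$ this counts the solutions of $x^n=1$, so the next statement generalizes a form of Frobenius's theorem.

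**Corollary 3.3.** *If $n$ is divisible by the $p$-part of the order of the twist of $\mathcal Z(\mathcal C)$, then $\nu_n(\mathcal C)/\dim\mathcal C$ is integral at every prime above $p$.*

*Proof.* By (F3), and (F4) with $W=\mathbf 1$, this number is $(u^n)_{00}$ computed in $\mathcal Z(\mathcal C)$. Since $u^n\in\rho(\Gamma_{p'})$, Theorem 3.2(4) applies. $\square$

We will repeatedly use a consequence of the AM–GM inequality: the conjugates of a totally positive algebraic integer $\alpha$ have mean at least $1$, with equality only for $\alpha=1$.

**Proposition 3.4.** *Suppose $\dim\mathcal M$ is an integer with $p$-part $p^v$. Then every nonzero number $p^v|(s_p)_{lj}|^2$ is a totally positive algebraic integer, and every $p$-block has at most $p^v$ elements.*

*Proof.* Row $l$ of $s_p=ss_{p'}^{-1}$ is $s_{0l}$ times the row vector
$$z_l=(\chi_l(X_i))_i\;s_{p'}^{-1}.$$
By Theorem 3.2(4), $z_l$ is integral at every prime above $p$. Since $f_l$ divides $\dim\mathcal M$, so is $p^v|(s_p)_{lj}|^2$. Theorem 3.2(4) for the other primes shows that $s_p$ is integral away from $p$. Total positivity holds because the entries are cyclotomic.

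As $s_{p'}\in \mathrm{GL}_{|I|}(O)$, the reduction of $z_l$ modulo $\mathfrak p$ is nonzero. It is the same for all $l$ in a block $B$. Thus some column $j$ has $(s_p)_{lj}\ne0$ for all $l\in B$. Average the identity $\sum_lp^v|(s_p)_{lj}|^2=p^v$ over conjugates to get $|B|\le p^v$. $\square$

**Corollary 3.5.** *If $\dim\mathcal M$ is an integer, then $N\mid4\dim\mathcal M$. In particular, the exponent of a semisimple Hopf algebra $H$ divides $4(\dim H)^2$.*

The previous general bounds were $(\dim\mathcal M)^{5/2}$ [EGNO, Corollary 8.18.2] and $(\dim H)^3$ [EG]. Ising categories have $N=4\dim\mathcal M$.

*Proof.* Let $p^a>1$ be the $p$-part of $N$. Suppose $t_p^{p^{a-1}}$ is scalar on $V_{B_0}$. Then so is its $\Gamma_p$-conjugate $u_p^{p^{a-1}}$, and $se_0$ is an eigenvector of $t_p^{p^{a-1}}$. This is impossible, because $se_0$ has no zero coordinate and $t_p^{p^{a-1}}$ is not scalar on $V$. Hence $\tau_j/\tau_0$ has order $p^a$ for some $j\in B_0$.

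One of $\tau_0,\tau_j$ has order $p^b$ with $b\ge a$. Conjugation by diagonal matrices shows that the spectrum of $t_p$ on $V_{B_0}$ is stable under $x\mapsto x^{c^2}$ for $p\nmid c$. The orbit of a root of order $p^b$ has $\varphi(p^b)/2$ elements for odd $p$, and at least $2^{b-3}$ for $p=2$. If $b=a$ and $p\le3$, then $c^2\equiv1\pmod p$, so this orbit cannot contain both $\tau_0$ and $\tau_j$.

In all cases $|B_0|>p^{a-1}$ for odd $p$, and $|B_0|>2^{a-3}$ for $p=2$. Proposition 3.4 gives $a\le v$ and $a\le v+2$ respectively. For $H$, take $\mathcal M=\mathcal Z(\operatorname{Rep}H)$. $\square$

## 4. Odd dimension

**Lemma 4.1.** *Let $\mathcal D$ be pre-modular, with a transparent object $\delta$ such that $\delta\otimes\delta\cong\mathbf 1$ and $\theta_\delta=-1$. Suppose $\Phi=\operatorname{FPdim}(\mathcal D)/2$ is odd. Then the $2$-regular simple objects span a fusion subcategory $\mathcal D_{\rm odd}$, and $\mathcal D\simeq\langle\delta\rangle\boxtimes\mathcal D_{\rm odd}$. If the Müger center of $\mathcal D$ is $\langle\delta\rangle$, then $\mathcal D_{\rm odd}$ is modular.*

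*Proof.* Take $p=2$. Since $\theta_{\delta\otimes X}=-\theta_X$, the simple objects fall into pairs $\{X,\delta\otimes X\}$. Each pair has at most one $2$-regular member.

Let $\varepsilon\in K_0(\mathcal D)\otimes\mathbb C$ be the idempotent that equals $1$ exactly at the characters congruent to $\operatorname{FPdim}$ modulo $\mathfrak p$. The proof of Lemma 3.1 shows that its coefficients lie in $O$. Embed $\mathcal D$ in the modular category $\mathcal Z(\mathcal D)$. By Theorem 3.2(2), $\varepsilon$ involves only $2$-regular objects.

The semisimple algebra $R=(K_0(\mathcal D)\otimes\mathbb C)/(\delta-1)$ has the pairs as a basis. Its primitive idempotent for the character $\operatorname{FPdim}$ is
$$e=\Phi^{-1}\sum_{\text{pairs}}\operatorname{FPdim}(X)\,X .$$
Since $\Phi$ is odd, the coefficients of $e$ lie in $O$. A character of $R$ congruent to $\operatorname{FPdim}$ is therefore nonzero on $e$, and so equals $\operatorname{FPdim}$. Thus $\varepsilon$ maps to $e$ in $R$.

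Comparing coefficients, every pair has a $2$-regular member, and
$$\varepsilon=\Phi^{-1}\sum_{X\ 2\text{-regular}}\operatorname{FPdim}(X)\,X .$$
These coefficients are positive and $\varepsilon^2=\varepsilon$. Hence every summand of a product of $2$-regular objects is $2$-regular. The remaining assertions follow because $\delta$ is transparent and each pair meets $\mathcal D_{\rm odd}$ exactly once. $\square$

**Proof of Theorem 1.** Let $\widetilde{\mathcal C}$ be the pivotalization of $\mathcal C$, which is spherical [ENO1, Remark 3.1 and Proposition 5.14]. Its simple objects are the two lifts $(X,\pm f)$ of each simple $X\in\mathcal C$. Here $f:X\to X^{**}$ is such that $f^{**}f$ is the canonical isomorphism $X\to X^{****}$. Forgetting $f$ is a tensor functor $\widetilde{\mathcal C}\to\mathcal C$.

The object $\delta=(\mathbf 1,-1)$ has dimension $-1$. Tensoring with it on either side changes $f$ to $-f$, so the identity maps make it an object of $\mathcal Z(\widetilde{\mathcal C})$ of order two. Its self-braiding is the identity. The formula $\theta_\delta d_\delta=\operatorname{Tr}c_{\delta,\delta}$ then gives $\theta_\delta=-1$.

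Let $\mathcal D$ be the centralizer of $\delta$ in $\mathcal Z(\widetilde{\mathcal C})$. Its Müger center is $\langle\delta\rangle$, and $\operatorname{FPdim}\mathcal D=2(\operatorname{FPdim}\mathcal C)^2$. By Lemma 4.1, $\mathcal D_{\rm odd}$ is modular of Frobenius–Perron dimension $(\operatorname{FPdim}\mathcal C)^2$.

Let $\mathcal C_0\subset\widetilde{\mathcal C}$ be the fusion subcategory formed by the summands of the objects $F(Z)$ with $Z\in\mathcal D_{\rm odd}$. It is spherical.

We claim $\delta\notin\mathcal C_0$. Otherwise $\mathbf 1\subset F(\delta\otimes Z)$ for some simple $Z\in\mathcal D_{\rm odd}$. By (F3) we would have $\theta_{\delta\otimes Z}=1$, so $\theta_Z=-1$. This contradicts $2$-regularity.

Consequently $\mathcal C_0$ contains at most one lift of each simple object of $\mathcal C$. So $\mathcal C_0\to\mathcal C$ is fully faithful.

Restricting half-braidings gives a braided functor $\mathcal D_{\rm odd}\to\mathcal Z(\mathcal C_0)$. A braided functor from a non-degenerate fusion category is fully faithful [DMNO, Corollary 3.26]. Therefore $\operatorname{FPdim}\mathcal C\le\operatorname{FPdim}\mathcal C_0$, and $\mathcal C_0\to\mathcal C$ is an equivalence.

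The last assertion of the theorem holds because $\operatorname{FPdim}\mathcal C$ divides $\dim\mathcal C$ [ENO1, Proposition 8.22]. $\square$

## 5. Prime global dimension

**Proof of Theorem 2.** Let $\dim\mathcal C=p$. For odd $p$, Theorem 1 makes $\mathcal C$ spherical. The cases $p\le5$ now follow from [O2, Example 5.1.2]. So assume $p\ge7$ and that $\mathcal C$ is not pointed.

Let $\mathcal M=\mathcal Z(\mathcal C)$, with $s=S/p$ and $t=T$. By (F2), $N$ is a nontrivial power of $p$. Below, $X$ runs over the simple objects of $\mathcal C$, and $Z$ over those of $\mathcal M$.

By (F3), the $d_X$ and the $d_Z$ generate the same real field $K\subset\mathbb Q(\zeta_N)$. Put $k=[K:\mathbb Q]$. If $k=1$, then $\operatorname{FPdim}\mathcal M$, which is one of the $f_l$, is an integer. Then $\operatorname{FPdim}\mathcal C=p$ and $\mathcal C$ is pointed [ENO1, Proposition 8.24 and Corollary 8.30]. Hence $k\ge2$.

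Write $\langle\alpha\rangle=\operatorname{Tr}_{K/\mathbb Q}(\alpha)/k$. In both $\mathcal C$ and $\mathcal M$, the $k$ conjugates of the dimension character are distinct, and hence orthogonal. This gives
$$\sum_X\langle d_X^2\rangle=p,\qquad\sum_X\langle d_X\rangle^2=\frac pk,\qquad\sum_Z\langle d_Z\rangle^2=\frac{p^2}k.\tag{4}$$
Some $d_X$ is irrational, so the first identity gives $\operatorname{rank}\mathcal C<p$. Also $k\le\operatorname{rank}\mathcal C$. Thus $p\nmid k$, so $K\subset\mathbb Q(\zeta_p)$ and $k\mid(p-1)/2$.

**Step 1: a bound on the rank.** We use a trace estimate from [MY] and [Y2]. The Gaussian periods $\eta_1,\dots,\eta_k$ form an integral basis of $K$, with
$$\operatorname{Tr}\eta_i=-1,\qquad\operatorname{Tr}(\eta_i\eta_j)=p\delta_{ij}-\frac{p-1}{k}.$$
For an irrational algebraic integer $\alpha=\sum a_i\eta_i$, the integers $a_i$ are not all equal. Hence
$$\langle\alpha^2\rangle-\langle\alpha\rangle^2=\frac p{k^2}\sum_{i<j}(a_i-a_j)^2\ge\frac{p(k-1)}{k^2}.$$

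By (4), the numbers $\langle d_X^2\rangle-\langle d_X\rangle^2$ sum to $p(k-1)/k$. So at most $k$ of the $d_X$ are irrational. The others are nonzero integers, and by the second identity in (4) there are at most $\lfloor p/k\rfloor=(p-1)/k$ of them. Therefore
$$\operatorname{rank}\mathcal C\le k+\frac{p-1}k\le\frac{p+3}2.\tag{5}$$

**Step 2: an averaged Gauss sum.** The matrices $G_a$ normalize $\langle T\rangle$, and $\theta_0=1$. So (F1) and (1) give
$$\begin{aligned}\sum_Z\theta_Z\,\sigma_a(d_Z)\sigma_b(d_Z)&=p^2(G_asTsG_b^{-1})_{00}=p^2(G_aT^{-1}sT^{-1}G_b^{-1})_{00}\\&=p^2(G_asG_b^{-1})_{00}=p^2\sigma_{ab}(s_{00})=p .\end{aligned}$$

For an $N$-th root of unity $\omega$, put
$$w(\omega)=\sum_{\theta_Z=\omega}\langle d_Z\rangle^2\in\mathbb Q_{\ge0}.$$
Averaging over $a$ and $b$ yields $\sum_\omega w(\omega)\,\omega=p$.

Since $N$ is a power of $p$, the coefficients of any rational linear relation among the $N$-th roots of unity are constant on cosets of $\mu_p$. So $w(\zeta)=w(1)-p$ for each primitive $p$-th root $\zeta$. By (4),
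$$\frac{p^2}k\ge w(1)+(p-1)\bigl(w(1)-p\bigr).$$
Hence
$$w(1)\le p-1+\frac pk\le\frac{3p-2}2.\tag{6}$$

**Step 3.** By (F3) we have $p=\sum_Zn_Z\langle d_Z\rangle$, and only objects with $\theta_Z=1$ contribute. The Cauchy–Schwarz inequality, with (5) and (6), gives
$$p^2\le\operatorname{rank}(\mathcal C)\,w(1)\le\frac{(p+3)(3p-2)}4 .$$
This says $(p-1)(p-6)\le0$, contradicting $p\ge7$. $\square$

## 6. Square-free global dimension

We recall the small representations of $\Gamma_p$ for odd $p$ [NW]. An irreducible representation of dimension at most $p$ factors through $\mathrm{SL}_2(\mathbb F_p)$, and $t_p$ has simple spectrum on it. It is one of the following:

- the trivial representation;
- the Steinberg representation, of dimension $p$;
- a cuspidal representation of dimension $p-1$, which has no $t_p$-fixed vector;
- a Weil representation $W^\pm$, of dimension $(p\pm1)/2$.

The Weil representations are the even and odd functions on $\mathbb F_p$, with
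$$t_p\delta_x=\psi(x^2)\delta_x,\qquad s_p\delta_x=\frac{\gamma}{\sqrt p}\sum_y\psi(-2xy)\delta_y,\qquad G_a\delta_x=\Big(\frac ap\Big)\delta_{x/a}.\tag{7}$$
Here $\psi$ is a nontrivial additive character and $|\gamma|=1$.

**Lemma 6.1.** *Let $\Delta=\dim\mathcal M$ be a square-free integer, and let $p\mid\Delta$. For every $p$-block $B$, the $\tau_0$-eigenspace of $t_p$ in $V_B$ is one-dimensional.*

*Proof.* The map $P_Bs_{p'}$ commutes with $\Gamma_p$. Put $y_B=P_Bs_{p'}e_0$. Then
$$t_py_B=\tau_0y_B,\qquad s_py_B=P_Bse_0\ne0 .$$
So the eigenspace is nonzero. Suppose its dimension is at least $2$.

By Proposition 3.4, all blocks have at most $p$ elements. If $t_p$ were scalar on $V_B$, then its conjugate $u_p$ would be too, contradicting Theorem 3.2(1). Thus $3\le|B|\le p$. So $p$ is odd, and $V_B$ is reducible because $t_p$ has a repeated eigenvalue.

Let $y=y_{B_0}$. For $a\equiv1\pmod{m_{p'}}$ we have $G_a\in\rho(\Gamma_p)$. Since $p$ divides $\Delta$ exactly once,
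$$\langle G_as_py,e_0\rangle=\sigma_a(s_{00})=\Big(\frac ap\Big)\Delta^{-1/2}.\tag{8}$$

**Case 1: $V_B$ has no one-dimensional subrepresentation.** Then $p\ge5$, and $V_B$ is a sum of two Weil representations, not both even. Hence the repeated eigenvalue $\tau_0$ is not $1$.

The intertwiner $P_Bs_{p'}:V_{B_0}\to V_B$ is nonzero, so $V_{B_0}$ has a Weil summand. By dimension, all its summands are Weil or trivial. Both $y$ and $e_0$ are $\tau_0$-eigenvectors. By (7), the left side of (8) therefore has the form
$$\Big(\frac ap\Big)(\alpha_1z+\alpha_2z^{-1}),\qquad z=\tau_0^{2a},$$
with $\alpha_1,\alpha_2$ independent of $a$. The equation $\alpha_1z+\alpha_2z^{-1}=\Delta^{-1/2}$ would then have $p-1\ge4$ solutions, which is impossible.

**Case 2: $V_B$ has a one-dimensional subrepresentation.** For $p\ge5$ it is trivial. For $p=3$ we make it trivial by twisting the action of $\Gamma_p$ on $V$ by a character of order dividing $3$. This rescales all $\tau_i$ by the same factor. It does not change $s_p$, the $G_a$, or the stable subspaces.

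Consider any block $B'$ with $|B'|\ge2$ such that $V_{B'}$ has nonzero invariants. No basis vector in $V_{B'}$ is invariant, by Theorem 3.2(1). So some nontrivial summand has a $t_p$-fixed vector. By dimension,
$$V_{B'}=W^+\oplus\mathbf 1^{\oplus h},\qquad h\ge1 .$$
The only repeated eigenvalue of $t_p$ here is $1$. Taking $B'=B$ shows that $\tau_0=1$.

Let $A=\{i\in B':\tau_i=1\}$, so that $|A|=h+1$. Let $c=\sum_{i\in A}c_ie_i$ be a $t_p$-fixed unit vector of $W^+$. Each $c_i$ is nonzero, since otherwise $e_i$ would be invariant. For $j\in B'\setminus A$ we have $e_j\in W^+$, and (7) gives
$$|\langle s_pc,c\rangle|^2=\frac1p,\qquad|\langle s_pc,e_j\rangle|^2=\frac2p .$$
Thus $2|c_i|^2=p|(s_p)_{ji}|^2$. By Proposition 3.4 these are totally positive algebraic integers, and they sum to $2$. Hence $h=1$ and $|c_i|^2=1/2$.

We claim that $y_{B'}$ has a nonzero invariant component. Otherwise $y_{B'}=\lambda c$, and $s_py_{B'}=P_{B'}se_0$ gives
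$$f_i^{-1}=\frac{|\lambda|^2}{2p}\quad(i\in A),\qquad f_j^{-1}=\frac{2|\lambda|^2}{p}\quad(j\in B'\setminus A).$$
Then $f_i=4f_j$. As $f_j$ is an algebraic integer and $f_i\mid\Delta$, this gives $4\mid\Delta$, which is false.

Apply the claim to $B$. Since $y_B$ is the image of $e_0$ under an intertwiner, $e_0$ also has a nonzero invariant component. Moreover $|B_0|\ge2$, because the coefficient $1/\Delta$ of $e_0$ in $\varepsilon_{\{0\}}$ is not in $O$.

So the analysis above applies to $B_0$. Its invariants form a line, on which both $y$ and $e_0$ have nonzero components. Their remaining components are multiples of $c$. By (7), the left side of (8) equals $\alpha_1+(\frac ap)\alpha_2$ with $\alpha_1\neq0$. Summing over $a$ contradicts (8). $\square$

**Proof of Theorem 3.** Fix $p\mid\Delta$. We first imitate Brauer's criterion for a normal $p$-complement.

Let $B$ be the block of the character $\operatorname{FPdim}$. If $X_i$ is $p$-regular, Lemma 6.1 shows that $P_Bs_{p'}e_i$ is a multiple of $y_B$. So $P_Bse_i$ is a multiple of $P_Bse_0$. This means that $\chi_l(X_i)$ is the same for all $l\in B$, and hence equals $\operatorname{FPdim}X_i$.

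By (2) and Theorem 3.2(2),
$$\varepsilon_B=\Big(\sum_{l\in B}f_l^{-1}\Big)\sum_{X_i\ p\text{-regular}}\operatorname{FPdim}(X_i)\,e_i .$$
As in Lemma 4.1, positivity shows that the $p$-regular objects span a fusion subcategory $\mathcal A$.

Let $\mathcal A'$ be its centralizer, so that $\dim\mathcal A\cdot\dim\mathcal A'=\Delta$. The symmetric category $\mathcal A\cap\mathcal A'$ has integer dimension. By Yu's Lagrange theorem [Y1, Theorem 3.1], the square of this integer divides $\Delta$. Thus the intersection is trivial, and $\mathcal M=\mathcal A\boxtimes\mathcal A'$ with both factors modular [DGNO, Theorems 3.10 and 3.13].

The only $p$-regular simple object of $\mathcal A'$ is $\mathbf 1$. By Theorem 3.2(3), for each prime $q\ne p$ the $q$-block of the unit of $\mathcal A'$ is a singleton. By Lemma 3.1 and (2), $\dim\mathcal A'$ is then prime to $q$. By (F2), $\dim\mathcal A'$ lies in a cyclotomic field of $p$-power conductor.

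On the other hand, (F2) shows that $\dim\mathcal A$ is prime to $p$ and lies in a cyclotomic field of conductor prime to $p$. Since the product of the two dimensions is $\Delta$, both are rational. Hence $\dim\mathcal A'=p$ and $\dim\mathcal A=\Delta/p$. Induction and Theorem 2 prove the first assertion.

For the pre-modular assertion, de-equivariantize by the maximal Tannakian subcategory of the Müger center. The twist is trivial on that subcategory, so the result $\mathcal D$ is pre-modular of square-free dimension. Either $\mathcal D$ is modular, or its Müger center is $\mathrm{sVec}$ with twist $-1$. In the latter case $\operatorname{FPdim}(\mathcal D)/2$ divides the odd integer $\dim(\mathcal D)/2$, so Lemma 4.1 splits off $\mathrm{sVec}$. $\square$

## 7. Three primes

We use the following results of [ENO2].

- Fusion categories of Frobenius–Perron dimension $q^ar^b$ are weakly group-theoretical (Theorem 1.6).
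- That class is closed under extensions, equivariantizations, Deligne products and quotients (Proposition 4.1).
- A pointed braided category with Müger center $\mathrm{sVec}$ is the product of $\mathrm{sVec}$ and a non-degenerate one (Proposition 2.6).
- An integral non-degenerate braided category with a simple object of prime power dimension greater than $1$ has a nontrivial symmetric subcategory (Corollary 7.2).
- An integral braided category with Müger center $\mathrm{sVec}$ and a simple object of odd prime power dimension greater than $1$ has a nontrivial Tannakian subcategory (Proposition 7.4).

Theorem 3.2 lets us find an object of prime power dimension by an argument modelled on that of Brauer and Tuan [BT].

**Proof of Theorem 4.** A fusion category is a quotient of its center. So it suffices to treat non-degenerate braided categories $\mathcal M$ whose Frobenius–Perron dimension is $p^eq^ar^b$ with $e\le2$. Take a counterexample of least dimension. Give it the spherical structure with $d_i=\operatorname{FPdim}X_i$ [ENO1, Propositions 8.23 and 8.24].

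All three primes divide $\dim\mathcal M$, and $\mathcal M$ is not pointed. By minimality it has no proper nontrivial modular subcategory. It also has no nontrivial Tannakian subcategory $\operatorname{Rep}G$. Otherwise it would be an equivariantization of a $G$-extension of a non-degenerate category of dimension $\dim\mathcal M/|G|^2$ [DGNO, §4.4].

It follows that the maximal pointed subcategory $\mathcal M_{\rm pt}$ is $\mathrm{Vec}$ or $\mathrm{sVec}=\langle\delta\rangle$. Let $\mathcal D$ be its centralizer. Then $\mathcal D$ is the adjoint subcategory [DGNO, Corollary 3.27], so it is integral [ENO1, Proposition 8.27]. Its Müger center is $\mathcal M_{\rm pt}$.

If $\mathcal M_{\rm pt}=\mathrm{sVec}$ and $p=2$, then $\dim(\mathcal D)/2$ is an odd integer greater than $1$. Lemma 4.1 then gives a proper nontrivial modular subcategory, a contradiction. So $\mathcal M_{\rm pt}=\mathrm{Vec}$ or $p$ is odd. Exchanging $q$ and $r$ if necessary, assume that $r$ is odd.

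Let $j\ne0$ lie in the $p$-block $B_0$. If $\mathcal M_{\rm pt}=\mathrm{sVec}$, then $\chi_j(\delta)=\pm1$ is congruent to $1$, so $X_j$ centralizes $\delta$. Also $X_j\not\cong\delta$, by Theorem 3.2(3). In either case, then, $X_j\in\mathcal D$ and $d_j$ is an integer greater than $1$.

Furthermore $p\nmid d_j$. Otherwise $f_j=\dim\mathcal M/d_j^2$ would be prime to $p$, and $\{j\}$ would be a block by (2) and Lemma 3.1.

By (F2), some $X_i$ is not $p$-regular. Its coefficient in $\varepsilon_{B_0}$ vanishes by Theorem 3.2(2). Dividing (2) by $s_{0i}s_{00}$, we obtain
$$1+\sum_{j\in B_0\setminus\{0\}}d_j\,\overline{\chi_i(X_j)}=0 .$$
Hence $q\nmid d_j$ for some $j\in B_0\setminus\{0\}$. Since $d_j^2\mid\dim\mathcal M$, this $d_j$ is a nontrivial power of the odd prime $r$.

If $\mathcal M_{\rm pt}=\mathrm{sVec}$, then $\mathcal D$ has a nontrivial Tannakian subcategory. If $\mathcal M_{\rm pt}=\mathrm{Vec}$, then $\mathcal M$ has a nontrivial symmetric subcategory. That subcategory is not $\mathrm{sVec}$, so it contains a nontrivial Tannakian one. Both conclusions are contradictions. $\square$
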